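\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Universal self-similar blowup without symmetry\\ for a family of nonlocal transport equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Okamoto--Sakajo--Wunsch models of transport and vortex stretching on the line. For a small positive transport parameter $a$, we show that \emph{every} singularity forming at a single simple zero of the vorticity is asymptotically self-similar, with one universal odd profile, and is stable in $H^3$. The data need not be symmetric, signed, or close to the profile. For odd data the same holds for $0<a\le 1/4$. The proof is based on an entropy functional.
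\end{abstract}

\section{Introduction}

In the 3D Euler equations, $\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u$, stretching amplifies the vorticity and transport may counteract it. Okamoto, Sakajo and Wunsch \cite{OSW} proposed to study this competition through the family
\begin{equation}\label{eq}
\omega_t+a\,u\omega_x=u_x\omega,\qquad u=-\int_0^xH\omega,\qquad H\omega(x)=\frac1\pi\,PV\!\int_\RR\frac{\omega(y)}{x-y}\,dy .
\end{equation}
The case $a=0$ is the explicitly solvable model of Constantin, Lax and Majda \cite{CLM}, and $a=1$ is De Gregorio's model \cite{DG}. The parameter used in \cite{EJ,EGM} is twice ours.

Elgindi and Jeong \cite{EJ} constructed smooth self-similar solutions for small $|a|$. Elgindi, Ghoul and Masmoudi \cite{EGM} proved that they are stable under small odd perturbations. Chen, Hou and Huang \cite{CHH} did so independently and also treated $a=1$, and Chen \cite{C} treated $a$ near $1/2$. Huang, Qin, Wang and Wei \cite{HQWW} then constructed profiles for all $a\le1$. Recently Huang and Li \cite{HL} proved that these are stable in finite codimension among odd solutions; see also \cite{Xu} for the spectrum at $a=0$. On the circle, Hou, Qin and Song \cite{HQS} proved blowup for a class of large odd data when $0<a<1$, and self-similar asymptotics for suitably selected data.

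For $a\neq0$, these descriptions of the singularity concern odd solutions that start near the profile. Our goal is to remove both restrictions.

\subsection*{Main Theorem}

We use two published results. By \cite[Theorem 2.1]{HQWW}, for $0<a\le1/4$ equation \eqref{eq} has a solution
\[
\omega=(T-t)^{-1}F_a\big(x/(T-t)^{c_a}\big),\qquad 0<c_a<1,
\]
where $F_a\in H^3(\RR)$ is odd, and $F_a(y)/y$ is positive, decreasing, and convex in $y^2$ for $y\geq0$. By \cite[Theorem 1]{EJ}, for small $|a|$ there is a branch of odd self-similar profiles in $H^3$, analytic in $a$, through $2y/(1+y^2)$. We will see that the two families agree up to dilation.

Let $X(\xi,t)$ be the flow of $au$. With $X_\xi=e^{ah}$ and $\omega\circ X=\omega_0e^h$, equation \eqref{eq} is an ODE for $h\in H^3$, which is locally Lipschitz by Calder\'on's commutator estimate. So the Cauchy problem is locally well posed in $H^3$. By the usual energy estimates, the solution continues as long as $\|\omega\|_{H^1}$ is bounded. If its lifespan $T$ is finite, we define the singular set
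\[
\Sigma=\Big\{\xi:\ \sup_{t<T}u_x(X(\xi,t),t)=\infty\Big\}.
\]
For $a>0$ this is a nonempty set of zeros of $\omega_0$ (Lemma \ref{traj}). Any given zero may be placed at the origin, since changing the base point of $u$ only produces a time-dependent translation.

\begin{theorem}\label{main}
There is $a_0>0$ such that the following holds for $0<a\le a_0$ and every $\omega_0\in H^3(\RR)$ with a simple zero at the origin.
\begin{itemize}
\item[(i)] Suppose that
\begin{equation}\label{S}
T<\infty\qquad\text{and}\qquad\Sigma=\{0\}.\tag{S}
\end{equation}
Then there are $\mu,\kappa>0$ such that
\[
\omega(x,t)=\frac1{T-t}\big(F_a(y)+\mathcal R(y,t)\big),\qquad y=\frac{\mu x}{(T-t)^{c_a}},
\]
where, as $t\to T$,
\[
\|\mathcal R(t)\|_{L^\infty(\RR)}\to0,\qquad \int_\RR|\mathcal R(y,t)|\frac{dy}{|y|}\lesssim(T-t)^\kappa .
\]
\item[(ii)] If \eqref{S} holds for $\omega_0$, then it holds for all data sufficiently close to $\omega_0$ in $H^3$, once the perturbed zero is translated to the origin.
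\item[(iii)] If $x\omega_0(x)\ge0$, and $H\omega_0\ge0$ at every other zero of $\omega_0$, then \eqref{S} holds.
\end{itemize}
\end{theorem}

In particular, every $\omega_0\in H^3$ with $\omega_0'(0)>0$ and no other zero blows up with profile $F_a$, and so do all nearby data. In the odd class the range of $a$ is explicit.

\begin{theorem}\label{main2}
Within the class of odd data, statements (i)--(iii) hold for every $0<a\le1/4$.
\end{theorem}

\begin{remark}
Theorem \ref{main} is false for $a=0$. In that case $2x/((T-t-kx)^2+x^2)$ is a solution satisfying \eqref{S} for each $k\in\RR$. Thus it is the transport term, however weak, that makes the singularity symmetric.
\end{remark}

\begin{remark}
One would like to have Theorem \ref{main} in the whole range of $a>0$ with focusing profiles. We do not prove this. Nor do we treat blowup at a degenerate zero or at several zeros at once. The local theorem of \cite{EGM} also covers small $a\le0$ and uses a weighted $H^1$ norm, so it is not contained in ours.
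\end{remark}

We borrow several ideas. The positivity in \eqref{ric} and the resulting ODE along trajectories are due to Bauer, Kolev and Preston \cite{BKP,P}. They are combined with a condition at the other zeros in \cite{HQS}, where the transported density $|\omega|^{-a}$ is also used to prove blowup. Our rescaling is the one in \cite{HL}, and weighted identities like those in the Appendix appear in \cite{EGM,CHH}. The relative entropy method goes back to Dafermos \cite{D} and DiPerna, and \eqref{szego} is a sum rule of Szeg\H{o} type (compare \cite{KS}).

\subsection*{Organization of the paper}
Section \ref{sec:coer} introduces the entropy and its coercivity. In Section \ref{sec:mod} we rescale the equation, show that the vorticity away from the zero is negligible, and prove (ii) and (iii). Section \ref{sec:en} proves exponential decay of the entropy relative to the profile. Section \ref{sec:proof} deduces (i).

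\section{Coercivity}\label{sec:coer}

Integrals are over $\RR$ unless indicated, and are principal values at $0$ when necessary. We put $r=1/y$ and write $dr$ for the measure $dy/y^2$. Let $\Lambda=H\partial_y$, $\la\psi_1,\psi_2\ra=\int\psi_1\Lambda\psi_2$ and $[\psi]^2=\la\psi,\psi\ra$. This seminorm ignores constants, is dilation invariant, and is lower semicontinuous under $L^1_{loc}$ convergence.

To $w\in H^3$ with $w(0)=0$ we associate $v=-\int_0^yHw$ and
\[
f=\frac wy,\qquad A=v'(0)=\frac1\pi\int f\,dy,\qquad k=v''(0)=\frac1\pi\int \frac fy\,dy,
\]
\[
b=A-\frac vy,\qquad p=A-v'=(yb)',\qquad \beta=\frac by .
\]
Then
\begin{equation}\label{kernel}
b(y)=\frac1\pi\int\big(1-K(y/y')\big)f(y')\,dy',\qquad K(t)=-\frac{\log|1-t|}{t}.
\end{equation}
Since $(1-K(t))/t\in L^2$, Minkowski's inequality gives
\begin{equation}\label{betaL2}
\|\beta\|_{L^2}\lesssim\int|f|\,|y|^{-1/2}dy .
\end{equation}

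Suppose now that $A>0$, $f(0)=1$, and $f>0$ on a compact interval $I$ around $0$. Set
\[
R=\operatorname{dist}(0,I^c),\qquad \nu=\int_{I^c}|f|\,dy+\sup_{I^c}|w| .
\]
We have $K\ge-1/e$ and $K(t)+K(-t)>0$, and $K$ is bounded apart from its logarithmic singularity. Splitting $f=f^+-f^-$ in \eqref{kernel}, we get
\begin{equation}\label{bbound}
b\le b_*A+C\nu,\qquad \int_{I^c}|b|\,dr\lesssim\frac{A+\nu}R,
\end{equation}
where $b_*=7/5$ in general and $b_*=1$ for odd $w$.

Let
\[
\Phi_a(t)=t-1+\frac{t^{-a}-1}a\ \ge\ \Phi_0(t)=t-1-\log t\ \gtrsim\ \min(|t-1|,|t-1|^2).
\]
If $\varrho=(1-t^{-a})/a$, then $\Phi_a(t)\ge e^\varrho-1-\varrho$. Maximizing in $\varrho$ gives
\begin{equation}\label{leg}
-\sigma\varrho-\Phi_a(t)\le(1-\sigma)\log(1-\sigma)+\sigma\le\sigma^2\qquad(\sigma\le1).
\end{equation}
We define the entropy by
\[
\rho=f^{-a}\mathbf 1_I,\qquad \Phi=f-1+\frac{\rho-1}a,\qquad \EE=\int\Phi\,dr .
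\]
It controls the distance from $f$ to the profiles of the case $a=0$, namely
\[
g_{A,k}(y)=\frac1{(1-ky/A)^2+(y/A)^2}.
\]

\begin{proposition}\label{coer}
We have
\begin{equation}\label{szego}
\EE-\frac{\pi(1+k^2)}A=\int_I\Big(\Phi_0\Big(\frac f{g_{A,k}}\Big)+\frac{\Phi_0(f^{-a})}a\Big)dr
+\int_{I^c}\Big(\frac f{g_{A,k}}+\log g_{A,k}-1-\frac1a\Big)dr .
\end{equation}
For fixed $a$, the last integral is $o(1)(1+k^2)/A$ as $A/R+\nu/A\to0$. Moreover,
\begin{equation}\label{lower}
(A+\nu)\EE\ge(\pi-o(1))(1+k^2)\qquad\text{as }(A+\nu)/R\to0 .
\end{equation}
\end{proposition}

\begin{proof}
By the definitions of $A$ and $k$, $\int f(1/g_{A,k}-1)\,dr=\pi(1-k^2)/A$. Since $\log g_{A,k}=-2\operatorname{Re}\log(1-(k+i)y/A)$, contour integration gives $\int\log g_{A,k}\,dr=-2\pi/A$. Adding these two integrals to $\EE$ proves \eqref{szego}.

The scaling $w\mapsto w(A\,\cdot)/A$ reduces the second claim to $A=1$. It then follows from $1/g_{1,k}=((r-k)^2+1)/r^2$ and $|r|\le1/R$ on $I^c$.

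For \eqref{lower}, apply \eqref{szego} to $f^+$ and discard the nonnegative terms. Replacing $f$ by $f^+$ increases $A$ by at most $\nu$, and changes $k$ and $\EE$ by at most $\nu/R$ and $\nu/R^2$.
\end{proof}

If $f\ge0$ everywhere, the same proofs give \eqref{bbound} and \eqref{lower} with $\nu$ replaced by $0$.

\section{Modulation and a priori bounds}\label{sec:mod}

\subsection{Localization of the singularity}

The function $z=u_x+i\omega$ extends analytically to the upper half-plane. By Lemma \ref{force},
\begin{equation}\label{ric}
(\partial_t+au\partial_x)z=\tfrac12z^2-a\mathcal F,\qquad \mathcal F\ge0 .
\end{equation}

\begin{lemma}\label{traj}
Let $a>0$ and $T<\infty$. Then $\Sigma\neq\emptyset$. If $\xi\in\Sigma$, then $\omega_0(\xi)=0$ and $u_x(X(\xi,t),t)\ge2/(T-t)$ for all $t$. On the trajectories starting outside a given neighborhood of $\Sigma$, $u_x$ is uniformly bounded above. If $\Sigma=\{0\}$ and this zero is simple, then $\omega_0'(0)>0$.
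\end{lemma}

\begin{proof}
Along a trajectory $\frac d{dt}u_x\le u_x^2/2$. If $u_x<2/(T-t)$ at some time, then $u_x$ is bounded above on that trajectory, and uniformly on nearby ones. The same holds uniformly for large $|\xi|$. If $\omega_0(\xi)\ne0$ and $u_x>0$ along the trajectory, then
\[
\frac d{dt}\frac{|z|^2}{|\omega|}=-\frac{2a\mathcal Fu_x}{|\omega|}\le0,
\]
so $u_x\le|z|^2/(2|\omega|)$ is bounded. This proves the second and third assertions.

Using $\operatorname{Re}\int zz_x^2=0$, we find
\[
\frac d{dt}\|\omega\|_{H^1}^2=\int u_x\big((2+a)\omega^2+(1-a)\omega_x^2+u_{xx}^2\big).
\]
For $a\le1$, the only range we consider, an upper bound on $u_x$ therefore allows continuation. Hence $\Sigma\ne\emptyset$.

Finally let $\Sigma=\{0\}$ be a simple zero. For $t$ near $T$, the real number $z(0)$ exceeds $u_x$ at every other zero of $\omega$. By the argument principle, $z$ omits the ray $(z(0),\infty)$ in the upper half-plane. If $\operatorname{Im}z_x(0)<0$, Rouch\'e's theorem would give a solution of $z=z(0)+\eta$ near $\eta/z_x(0)$ in that half-plane, for small $\eta>0$. So $\omega_x(0,t)>0$, and this sign is conserved.
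\end{proof}

\subsection{The modulation laws}

Assume \eqref{S} or the hypothesis of (iii). Then $\alpha(t)=u_x(0,t)>0$. Fix $\xi_0$ with $\omega_0(\xi)/\xi>0$ on $[-\xi_0,\xi_0]$. Choose $N(0)\ge\alpha(0)/2$ and set
\[
N_t=\alpha N-N^2,\qquad \ell=\frac N{\omega_x(0,t)},\qquad s=\int_0^tN,\qquad w(y,s)=\frac{\omega(\ell y,t)}N .
\]
We use the notation of Section \ref{sec:coer} with $I=\ell^{-1}X([-\xi_0,\xi_0],t)$. Then $w_y(0)=1$, $A=\alpha/N$, and
\begin{equation}\label{resc}
Dw=(1-p)w,\qquad D=\partial_s+(1-ab)y\partial_y,\qquad \frac{N_s}N=A-1,\qquad\frac{\ell_s}\ell=aA-1 .
\end{equation}

\begin{proposition}
We have
\begin{align}
A_s&=A-\tfrac12A^2-\tfrac a\pi[b]^2,\qquad k_s=-\tfrac{2a}\pi\la b,\beta\ra,\label{laws}\\
\EE_s&=-\EE+\tfrac\pi4(2-a)(1+a)(1+k^2)-a(1+a)[\beta]^2+a(2-a)\int\Phi b\,dr.\label{ent}
\end{align}
In particular $A\le2$.
\end{proposition}

\begin{proof}
Write $w_s=(w-yw_y)+(aybw_y-pw)$. For $j=1,2,3$,
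\[
\int y^{-j}(aybw_y-pw)=\int y^{-j}w\,(ajb-(1+a)p).
\]
Lemma \ref{ident} now gives \eqref{laws} and, for $B=\int(f-1)\,dr$,
\[
B_s=-B+\tfrac\pi4(2-a)(k^2-1)-3a[\beta]^2 .
\]
Since $I$ moves with the flow, $D\rho=a(p-ab)\rho$ in distributions. Integrating by parts and using $\int(p-ab)\,dr=\frac\pi2(2-a)$, we obtain
\[
(\EE-B)_s=-(\EE-B)+\tfrac\pi2(2-a)+(2-a)\int(\rho-1)b\,dr .
\]
Finally $\rho-1=a\Phi-a(f-1)$, and Lemma \ref{ident} gives
\begin{equation}\label{fb}
\int(f-1)b\,dr=-\tfrac\pi4(1+k^2)-[\beta]^2 .
\end{equation}
Adding the two evolution equations proves \eqref{ent}.
\end{proof}

\subsection{The outer region}

From now on, either $a\le1/10$, or $a\le1/4$ and the data are odd. In both cases
\begin{equation}\label{num}
ab_*\le\tfrac14,\qquad \tfrac14(2-a)(1+a)+a(2-a)b_*\le\tfrac{63}{64}.
\end{equation}

\begin{proposition}\label{outer}
Statements (ii) and (iii) hold. Under \eqref{S}, both $s$ and $\int A\,ds$ tend to infinity as $t\to T$, and
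\begin{equation}\label{small}
\nu/A+1/R\lesssim\eps(s):=e^{-s/200}.
\end{equation}
\end{proposition}

\begin{proof}
Put $J=\exp\int\alpha\,dt=\exp\int A\,ds$. Then $J\le e^{2s}$ and $N=N(0)Je^{-s}$.

Assume \eqref{S}. By Lemma \ref{traj}, $J\to\infty$, so $s\to\infty$. On the trajectories with $|\xi|\ge\xi_0$, $u_x$ is bounded above, so $\omega$ is bounded there in $L^2\cap L^\infty$. Hence $N\nu\lesssim\log(2+1/(\ell R))$. The endpoints of $I$ move with the flow, so \eqref{bbound} gives
\[
(\log \ell R)_t\ge-C\alpha-CN\nu,\qquad (\log R)_s\ge1-\tfrac14A-C\nu .
\]
Gronwall's inequality yields $N\nu\le C(1+\log J)$. Splitting the time integral at $T-\eta$, we get for any $\eta>0$
\begin{equation}\label{nuint}
\int_0^s\nu\,ds'=\int_0^tN\nu\,dt'\le C_\eta+C\eta\log J .
\end{equation}
Fix $\eta$ small. Then $1/R\lesssim e^{-s}J^{1/3}\le e^{-s/3}$, and $(A+\nu)/R\lesssim J^{-1/6}\to0$.

Since $\Phi\ge-C\mathbf 1_{I^c}$, \eqref{bbound} gives
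\[
\int\Phi b\,dr\le(b_*A+C\nu)\EE+C(A+\nu)/R .
\]
With \eqref{lower} and \eqref{num}, equation \eqref{ent} becomes
\[
(\log\EE)_s\le-1+\big(\tfrac{63}{64}+o(1)\big)A+C\nu .
\]
Thus $\EE\lesssim e^{-s}J^{99/100}$. Using \eqref{lower} again, we find for all late times
\begin{equation}\label{rate}
\alpha=N(A+\nu)-N\nu\ge cJ^{1/100}-C(1+\log J).
\end{equation}
So $\nu/A=N\nu/\alpha\lesssim J^{-1/200}$. Since $N\ge\alpha/2\ge1/T$, we have $J\gtrsim e^s$, and \eqref{small} follows.

\emph{Proof of (iii).} Suppose $T=\infty$. Then $e^s=1+N(0)\int_0^tJ\to\infty$. As $f\ge0$, the estimates above hold with $\nu$ replaced by $0$, and $A/R\lesssim e^{-s/3}\to0$. They give $J_t=\alpha J\ge cJ^{1+1/100}$ for large $t$, which is impossible. So $T<\infty$, and $\Sigma=\{0\}$ by Lemma \ref{traj}.

\emph{Proof of (ii).} Consider a nearby solution with lifespan $\tilde T$, and keep the same $\xi_0$. Use continuous dependence up to a time close to $T$, and $\frac d{dt}u_x\le u_x^2/2$ afterwards. For small $\eta$, this bounds $u_x$ above on the trajectories with $|\xi|\ge\xi_0$ for $t<\min(\tilde T,T+\eta)$, uniformly in the perturbation. Hence \eqref{nuint}, and \eqref{rate} from a fixed time $t_0<T$ on, hold with uniform constants as long as $t<\min(\tilde T,T+\eta)$ and $\alpha>0$.

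Choose $t_1\in(t_0,T)$ with $J(t_1)$ very large, and then take the perturbation small. By \eqref{rate}, $\alpha$ stays positive and $J_t\ge\frac c2J^{1+1/100}$ after $t_1$. This forces $\tilde T<T+\eta$. The singular set consists of zeros in $[-\xi_0,\xi_0]$, so it is $\{0\}$.
\end{proof}

\section{Energy estimates}\label{sec:en}

Assume \eqref{S}, and let $s$ be large. In this section the constants in $O(\eps)$ may depend on $a$ and on the solution, while those denoted $c,C$ do not.

\subsection{The relative entropy}

The profile equation at the origin gives $-HF_a(0)=(1+c_a)/(1-a)>1$. Consequently a positive multiple $W$ of a dilate of $F_a$ is a steady state of \eqref{resc} with $W'(0)=1$. We mark its quantities with a bar, and put $g=W/y$ and $\theta=yW'/W$. Then
\begin{equation}\label{prof}
1<\bar A<2,\qquad c_a=\frac{1-a\bar A}{\bar A-1},\qquad \theta=\frac{1-\bar p}{1-a\bar b}\le1,\qquad 0\le\bar p\le3\bar b<3\bar A .
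\end{equation}
Here $\bar A<2$ follows from \eqref{laws}, and $\bar b<\bar A$ from \eqref{kernel}. To check $0\le\bar p\le3\bar b$, note that by convexity $g$ is a positive superposition of dilates of $(1-y^2)_+$. For $f=(1-y^2)_+$,
\[
\frac{p(y)}{y^2}=\frac2\pi\Big(1+\frac{1-y^2}{2y}\log\Big|\frac{1+y}{1-y}\Big|\Big),
\]
which is positive and decreasing on $(0,\infty)$. So $b=y^{-1}\int_0^yp\ge p/3$.

Write $\delta f=f-g$, $\delta b=b-\bar b$, and so on. For $m=0,2$ define
\[
\varrho=\frac{1-g^a\rho}a,\qquad G=\delta f-g\varrho,\qquad E_m=\int G\,y^{-m}dy,
\]
\[
n_m=m+1-(1+a)\theta,\qquad d_m=(1-a\bar b)n_m-(1-a).
\]
On $I$ we have $G=g\Phi_a(f/g)\ge0$ and
\begin{equation}\label{pins}
|\delta f|\le C(\sqrt{gG}+G).
\end{equation}

\begin{lemma}\label{relent}
We have
\begin{align*}
(E_2)_s&=\tfrac\pi4(2-a)k^2-3a[\delta\beta]^2-\int(d_2G+an_2g\varrho\,\delta b)\,dr,\\
(E_0)_s&=-\tfrac\pi2(\delta A)^2-a[\delta b]^2-\int(d_0G+an_0g\varrho\,\delta b)\,dy .
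\end{align*}
\end{lemma}

\begin{proof}
Let $\gamma=ab-p$ and $\gamma'=(1-ab)(\theta-1)$. Then $Df=\gamma f$, $D\rho=-a\gamma\rho$, $Dg=\gamma'g$, and $\gamma-\gamma'=a\theta\,\delta b-\delta p$. It follows that
\[
DG=\big((1+a)\gamma'-a\gamma\big)G+(1+a)(\gamma-\gamma')\delta f .
\]
There are no boundary terms on integrating by parts, because $G=O(y^2)$ at $0$ and $yG\to0$ at infinity. Therefore
\begin{align*}
(E_m)_s&=\int y^{-m}\Big(\big(1-a-(1-ab)n_m\big)G+(1+a)(a\theta\,\delta b-\delta p)\delta f\Big)\\
&=\int y^{-m}\Big(-d_mG-an_mg\varrho\,\delta b+\big(a(m+1)\delta b-(1+a)\delta p\big)\delta f\Big).
\end{align*}
Apply Lemma \ref{ident} to $w-W$, whose slope at $0$ vanishes.
\end{proof}

\subsection{Odd solutions}

\begin{proposition}\label{odd}
If $\omega_0$ is odd and $0<a\le1/4$, then $E_2=O(\eps)$.
\end{proposition}

\begin{proof}
Put $n=n_2\ge2-a$ and $d=d_2-\frac1{10}$. Since $(1-2a)(2-a)-(1-a)\ge\frac18$, $\bar b<2$ and $b\le2+o(1)$, we have $d>0$ and
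\[
d-an\,\delta b=(1-ab)n-(1-a)-\tfrac1{10}>0 .
\]
So \eqref{leg} applies with $\sigma=an\,\delta b/d$. On $I$ it gives
\begin{equation}\label{point}
-dG-ang\varrho\,\delta b\le\frac{a^2n^2}d\,g(\delta b)^2 .
\end{equation}

We claim that $an^2(2-\bar b)\le3d$. This is equivalent to
\[
a(n-3)(2-\bar b)+6a+\frac{3(11/10-a)}n\le3 .
\]
For $n\le3$ it follows from $(1-2a)n\ge\frac{11}{10}-a$. Let $n=3+j$ with $j>0$. By \eqref{prof}, $j\le5(3\bar b-1)/(4-\bar b)$, that is, $2-\bar b\le(25-2j)/(j+15)$. For fixed $n$ and $\bar b$ the left side above increases with $a$. So it suffices to check that
\[
\frac{j(25-2j)}{j+15}+\frac{10.2}{j+3}\le6 .
\]
The first term is at most $4$, since $2j^2-21j+60>0$. This settles $j\ge9/4$. For $j\le9/4$, bound the first term by $5j/3$. The resulting convex function is below $6$ at both endpoints, and the claim follows.

On $(0,\infty)$ we have $\bar v=y(\bar A-\bar b)>0$ and $\Lambda\bar v=W$. On odd functions, $\Lambda$ has the negative off-diagonal kernel $-\frac1\pi((x-y)^{-2}-(x+y)^{-2})$ for $x,y>0$. The ground state substitution therefore gives $[\psi]^2\ge\int\psi^2W/\bar v$ for odd $\psi\in H^1$. In particular,
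\[
3a[\delta\beta]^2\ge\int\frac{3a\,g(\delta b)^2}{2-\bar b}\,dr\ge\int\frac{a^2n^2}d\,g(\delta b)^2dr .
\]
The integrals over $I^c$ are $O(\eps)$ by \eqref{bbound} and \eqref{small}. Since $k=0$, Lemma \ref{relent} and \eqref{point} give $(E_2)_s\le-\frac1{10}E_2+O(\eps)$.
\end{proof}

For small $a>0$, the profile of \cite{EJ} also gives a steady state of \eqref{resc}. It is positive on $(0,\infty)$ by uniqueness for the steady ODE, so Proposition \ref{odd} shows that it equals $W$. Thus
\[
\|W-yg_0\|_{H^3}\le Ca,\qquad g_0=g_{2,0}=(1+y^2/4)^{-1}.
\]
With $\theta_0=(4-y^2)/(4+y^2)$, it follows that
\begin{equation}\label{close}
|\bar A-2|+\|\theta-\theta_0\|_{L^\infty}\le Ca,\qquad g\le(1+Ca)g_0 .
\end{equation}
For the last bound, write $\log(g/g_0)=\int_0^y(\theta-\theta_0)\,dy'/y'$. By \eqref{prof}, $|\theta-\theta_0|\le Ca|y|$. Moreover $\theta-\theta_0$ is the negative constant $1-1/c_a$ plus a function of $L^2$ norm at most $Ca$.

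\subsection{Large solutions without symmetry}

Set
\[
E=E_2+\tfrac14E_0=\int G\phi\,dy,\qquad \phi=\frac1{y^2}+\frac14=\frac1{y^2g_0}.
\]

\begin{proposition}\label{attr}
For each $\eta>0$ there is $a_\eta>0$ such that $\limsup_{s\to\infty}E\le\eta$ for all $0<a\le a_\eta$ and all solutions satisfying \eqref{S}.
\end{proposition}

\begin{proof}
Let $P=A\EE$. By \eqref{laws} and \eqref{ent}, $P_s=A\Gamma$, where
\[
\Gamma=-\frac{P-\pi(1+k^2)}2+a\Big(\frac\pi4(1-a)(1+k^2)-(1+a)[\beta]^2-\frac{P[b]^2}{\pi A^2}+(2-a)\int\Phi b\,dr\Big).
\]
We claim that there is $c_\eta>0$ such that, for $a\le c_\eta$ and $s$ large (depending on the solution),
\begin{equation}\label{claim}
P\ge\pi+\eta\quad\Longrightarrow\quad\Gamma\le-c_\eta a .
\end{equation}

Suppose not. Then there is a sequence $a\to0$ of solutions, each with arbitrarily late times at which $P\ge\pi+\eta$ and $\Gamma\ge-o(a)$. The quantities $P,k,\Gamma$ are invariant under $w\mapsto w(A\,\cdot)/A$, so we normalize $A=1$. By \eqref{small} and Proposition \ref{coer}, we may choose the times so late that $\nu+1/R=o(a)$, $b\le3/2$, and
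\[
P=\pi(1+k^2)(1+o(a))+\Delta_1+\Delta_2,\qquad
\Delta_1=\int_I\Phi_0\Big(\frac f{g_{1,k}}\Big)dr,\quad \Delta_2=\int_I\frac{\Phi_0(f^{-a})}a\,dr .
\]
Since $\int\Phi b\,dr\le\frac32P+o(1)$, the inequality $\Gamma\ge-o(a)$ implies
\begin{equation}\label{cpt}
\Delta_1+\Delta_2\le Ca(1+k^2),\qquad [b]\le C .
\end{equation}
After passing to a subsequence there are two cases.

\emph{Case 1: $|k|\to\infty$.} We have $f\,dy=(f/g_{1,k})\,dr/((r-k)^2+1)$ and $t\le2\Phi_0(t)+2$. So for each $\tau>0$,
\[
\int_{I\cap\{|r-k|>\tau|k|\}}f\,dy\le\frac{2\Delta_1}{\tau^2k^2}+\frac4{\tau|k|}\to0 .
\]
Thus the unit mass $f\,dy/\pi$ concentrates at $ky=1$. By \eqref{kernel}, $b(\cdot/k)\to1-K$ in $L^1_{loc}$. The logarithmic singularity gives $[K]=\infty$, which contradicts \eqref{cpt}.

\emph{Case 2: $k$ converges.} Call the limit $k$ again. Then $P\to\pi(1+k^2)=\int\Phi_0(g_{1,k})\,dr$, so $k\ne0$. Along a subsequence $f\to g_{1,k}$ almost everywhere, and in $L^1(dy)$ by Scheff\'e's lemma. Hence $b$ and $\beta$ converge almost everywhere, along a further subsequence, to the corresponding functions for $g_{1,k}$.

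Apply Fatou's lemma to the two seminorms, to $\Delta_2/a$, and to $\int_I\Phi(\frac32-b)\,dr$. This gives $\limsup\Gamma/a\le\Gamma_1(k)$, where
\begin{equation}\label{G1}
\Gamma_1(k)=-\frac14\int(\log g_{1,k})^2dr+\frac\pi4(1+k^2)-[\beta]^2-(1+k^2)[b]^2+2\int\Phi_0(g_{1,k})b\,dr
\end{equation}
and $b,\beta$ are those of $g_{1,k}$. By Lemma \ref{family}, $\Gamma_1(k)<0$. This contradiction proves \eqref{claim}.

Since $\int A\,ds=\infty$, \eqref{claim} gives $\limsup P\le\pi+\eta$. By \eqref{szego},
\[
\limsup_{s\to\infty}\Big(\pi k^2+A\int_I\Phi_0(f/g_{A,k})\,dr\Big)\le\eta .
\]
Then \eqref{ent} gives $\limsup\EE\le\pi/2+C(\eta+a)$. As $\liminf P\ge\pi$, we get $\liminf A\ge2-C(\eta+a)$.

Now take any sequence of solutions with $a\to0$, evaluated at sufficiently late times. We have shown that $A\to2$, $k\to0$, $\EE\to\pi/2$, and $f\to g_0$ locally in measure. By Scheff\'e's lemma, $f\to g_0$ in $L^1(dy)$ and $\Phi\to\Phi_0(g_0)$ in $L^1(dr)$. On $I$ we have
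\[
0\le G\le C(\Phi+y^2)\quad(|y|\le1),\qquad 0\le G\le f+g(\Phi+1)\quad(|y|\ge1).
\]
The first bound uses $\frac12\le g\le1$ and $|g-1|\le C|y|$, and the second uses $g\le1$. Since $g\le C/y^2$ and $G\to0$ locally in measure, generalized dominated convergence gives $E\to0$. This proves the proposition.
\end{proof}

\subsection{Decay of the asymmetry}

\begin{proposition}\label{decay}
There is $a_0>0$ such that, for $0<a\le a_0$, $E_2$ decays exponentially in $s$.
\end{proposition}

\begin{proof}
By Proposition \ref{attr}, we may assume that $E$ stays below a small absolute constant. By \eqref{pins} and \eqref{betaL2},
\begin{equation}\label{quad}
k^2+\|\delta\beta\|_{L^2}^2\le CE+O(\eps).
\end{equation}
By \eqref{close},
\[
d_2y^{-2}+\tfrac14d_0=(1+O(a))\phi,\qquad n_2y^{-2}+\tfrac14n_0=n\phi,\quad n=2+O(a).
\]
Since $\delta b\le3$, \eqref{leg} gives $-ng\varrho\,\delta b\le C(G+g(\delta b)^2)$ on $I$. Also $g\phi\le2y^{-2}$. Put $\mathcal D=[\delta\beta]^2+[\delta b]^2$. Lemma \ref{relent} and \eqref{quad} yield
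\begin{equation}\label{Es}
E_s\le-E+\tfrac\pi2k^2+CaE-\tfrac a4\mathcal D+O(\eps).
\end{equation}

We next bound $E-\frac\pi2k^2$ from below. Choose $\lambda=1-O(a)\le1$ with $\lambda g\le g_0$, and let $\hat f=g_0+\lambda\mathbf 1_I\delta f>0$. Its moments are
\[
\hat k=\lambda k+O(\eps),\qquad \hat A=2+\lambda\,\delta A+O(\eps)\le2+Ca+O(\eps),
\]
where we used $A\le2$. By convexity, $\Phi_0(\hat f/g_0)\le(\lambda g/g_0)\Phi_0(f/g)$ on $I$. Let $\hat\Delta=\int\Phi_0(\hat f/g_{2,\hat k})\,dr$. The computation that proved \eqref{szego} gives
\[
E+O(\eps)\ge\int\Phi_0(\hat f/g_0)\,dr=\hat\Delta+\pi\hat k^2(1-\hat A/4).
\]
Hence, for a suitable $C_1$,
\[
\Delta:=E-\tfrac\pi2k^2+C_1ak^2\ge\hat\Delta-O(\eps).
\]
Now \eqref{Es} becomes
\begin{equation}\label{Es2}
E_s\le-\tfrac12\Delta+C_2ak^2-\tfrac a4\mathcal D+O(\eps).
\end{equation}

We turn to $k$. By parity $\la\bar b,\bar\beta\ra=0$, so
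\[
\la b,\beta\ra=\int\Psi_a\,\delta\beta+\la\delta b,\delta\beta\ra,\qquad\Psi_a=\Lambda\bar b+y\Lambda\bar\beta=\frac3{y^2}\int_0^yW-\frac{2W}y .
\]
By Hardy's inequality, $\Psi_a\to\Psi_0$ in $L^2$ as $a\to0$. Let $\dot\beta$ be the derivative at $k=0$ of the function $\beta$ associated with $g_{2,k}$. Decompose $\hat f-g_0=(g_{2,\hat k}-g_0)+(\hat f-g_{2,\hat k})$ and use \eqref{betaL2}. This gives
\[
\|\delta\beta-k\dot\beta\|_{L^2}\le C(k^2+\hat\Delta^{1/2})+O(\eps).
\]
Differentiating \eqref{drift} at $k=0$ gives $\int\Psi_0\dot\beta=2\pi(3\log2-2)>0$. Therefore, by \eqref{laws},
\begin{equation}\label{ks}
(k^2)_s\le-c_1ak^2+Ca\Delta+Ca|k|\mathcal D+O(\eps).
\end{equation}

Let $M=(C_2+1)/c_1$. If $a_0$ is small enough, then $CMa\le\frac14$, and also $CM|k|\le\frac14$ by Proposition \ref{attr} and \eqref{quad}. Adding \eqref{Es2} and $M$ times \eqref{ks}, we obtain
\[
(E+Mk^2)_s\le-\tfrac14\Delta-ak^2+O(\eps)\le-ca(E+Mk^2)+O(\eps).
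\]
Since $-O(\eps)\le E_2\le E+O(\eps)$, the proof is complete.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}\label{sec:proof}

Only (i) remains. Constants may now depend on the solution. By Propositions \ref{odd} and \ref{decay}, after decreasing the exponent in $\eps$ we have $|E_2|+\nu+1/R\lesssim\eps$.

\subsection{Convergence of the parameters}

Let $L=\eps^{-1/5}$. By \eqref{pins},
\[
\int_{|y|\le L}|\delta f|(1+|y|^{-1/2})\lesssim L^2\eps^{1/2}.
\]
Also $\int_{|y|>L}g\lesssim L^{-1/2}$ and $\int|f|\lesssim1$. With \eqref{betaL2}, these give
\[
\int(\delta f)^-+\|\delta\beta\|_{L^2}\lesssim\eps^{1/10}.
\]
In particular $\delta A\ge-C\eps^{1/10}$. Since $y\Lambda\bar b=y^{-1}\int_0^yW-W\in L^2$, we also have $|\la\bar b,\delta b\ra|\lesssim\eps^{1/10}$. So \eqref{laws} gives
\[
(\delta A)_s=\Big(1-\frac{A+\bar A}2\Big)\delta A-\frac a\pi[\delta b]^2+O(\eps^{1/10}).
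\]
As $\bar A>1$, $\delta A$ decays exponentially and $\int^\infty[\delta b]^2ds<\infty$. Then $\int|\delta f|=\pi\delta A+2\int(\delta f)^-$ decays exponentially as well.

We integrate the equations for $N$ and $\ell$ in \eqref{resc}, together with $dt=ds/N$. For some $\kappa,\ell_*>0$,
\[
(T-t)N=\frac{1+O((T-t)^\kappa)}{\bar A-1},\qquad \ell=\ell_*(T-t)^{c_a}\big(1+O((T-t)^\kappa)\big).
\]
The function $W/(\bar A-1)$ is a dilate of $F_a$, and $W'=\theta g\in L^1$. This proves the integral estimate in (i). It remains to show that $w\to W$ uniformly.

\subsection{Uniform convergence}

Now write $z=v_y+iw$, and let $Z=Z_1+iZ_2=(z_y-k-i)/y$. Then $Z\in L^2$ and $Z_1=-HZ_2$. By \eqref{bbound}, \eqref{num} and $A\to\bar A<2$, there is $c_0\in(0,1)$ with $2ab\le1-c_0$ for large $s$. By \eqref{ric} and \eqref{laws},
\[
D(-p)\le-p+\tfrac12p^2+\tfrac a\pi[b]^2,\qquad D|w|=(1-p)|w| .
\]
A trajectory crosses $y_0\le|y|\le(1+3\tau)y_0$ outward in time at most $6\tau$, and $[b]^2\in L^\infty+L^1(ds)$. So we can fix $\tau>0$, independent of $y_0$ and $M$, such that the bounds
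\begin{equation}\label{in}
p\ge-c_0/8,\qquad|w|\le M
\end{equation}
at one point of a crossing imply, for the rest of it,
\begin{equation}\label{out}
p\ge-c_0/4,\qquad|w|\le2M .
\end{equation}

\begin{lemma}\label{local}
Let $s_1$ be large, and suppose that \eqref{out} holds for $|y|\le(1+3\tau)y_0$ and $s_1\le s\le s_2$. Then $\|Z\|_{L^2(|y|\le(1+\tau)y_0)}\le C$ on $[s_1,s_2]$. The constant is independent of $s_2$ and stays bounded as $y_0\to0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff at scale $y_0$, nonincreasing in $|y|$, equal to $1$ for $|y|\le(1+\tau)y_0$ and to $0$ for $|y|\ge(1+2\tau)y_0$. Put
\[
\psi=\chi Z_2,\qquad\tilde\psi=-H\psi,\qquad\mathcal C=\chi Z_1-\tilde\psi=H(\chi Z_2)-\chi HZ_2 .
\]
Insert $Z_2=f_y+(f-1)/y$ in the commutator and integrate by parts. For $j=0,1$,
\[
|\partial_y^j\mathcal C|\lesssim\frac{y_0^{1/2}}{(y_0+|y|)^{1+j}}\int\frac{y_0^{1/2}|f(y')-1|}{|y'|(y_0+|y'|)}\,dy'\lesssim\frac{y_0^{1/2}}{(y_0+|y|)^{1+j}} .
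\]
The last step uses $|f-1|\lesssim|y|+\sqrt G+G$ for $|y|\le1$, and the bounds on $E_2$ and $\int|f|$. In particular $\|\chi Z\|_{L^2}\le2\|\psi\|_{L^2}+C$.

Differentiating \eqref{resc} gives
\[
DZ_2=-\big(1-ab+(1-a)p\big)Z_2+wZ_1+\sigma,\qquad\sigma=kf-(1-a)p/y .
\]
The identity $\operatorname{Re}\int(z-A)(\tilde\psi+i\psi)^2=0$ reads $2\int w\psi\tilde\psi=\int p(\psi^2-\tilde\psi^2)$. The flow is outgoing, so the term with $\chi'$ has a good sign. Hence
\[
\frac d{ds}\|\psi\|_{L^2}^2\le\int\big(-1+2ab-(1-a)p\big)\psi^2-\int p\tilde\psi^2+2\int\psi(w\mathcal C+\chi\sigma).
\]
The first integral is at most $-\frac34c_0\|\psi\|^2_{L^2}$.

For the second, take a cutoff $\chi_1$ equal to $1$ on the support of $\chi$ and supported in $|y|\le(1+3\tau)y_0$. Where $\chi_1\ne1$ we have $\tilde\psi=-\mathcal C$. Since $-p\le-Hw$,
\[
-\int p\tilde\psi^2\le\frac{c_0}4\|\psi\|_{L^2}^2+\int w\,H\big((1-\chi_1)\mathcal C^2\big)\le\frac{c_0}4\|\psi\|_{L^2}^2+C\int|f| .
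\]

Finally, $|\sigma|\lesssim|z-A|/|y|$, and the monotonicity of $\chi$ gives $\chi|z-A|/|y|\le C+|y|^{1/2}\|\chi Z\|_{L^2}$. We use this for $|y|\le y_1$, with $y_1$ small and fixed. On the rest of the support of $\chi$, if any, $z$ is bounded in $L^2$ by \eqref{out} and $\int|f|\lesssim1$. So $\|\chi\sigma\|_{L^2}\le C+Cy_1\|\psi\|_{L^2}$. Altogether,
\[
\frac d{ds}\|\psi\|^2_{L^2}\le-\frac{c_0}4\|\psi\|_{L^2}^2+C .\qedhere
\]
\end{proof}

Fix $s_1$ large and $M=1$. For small $y_0$, \eqref{in} holds strictly at time $s_1$ on $|y|\le(1+3\tau)y_0$. As long as it persists on $|y|\le y_0$, Lemma \ref{local} applies and gives $|z-A|\le Cy_0$ there. For small $y_0$ this improves \eqref{in}. So $Z$ is bounded in $L^2(|y|\le y_0)$ for all $s\geq s_1$.

Suppose that this last bound holds for some $y_0$ and all large $s$. Then $z$ is precompact in $C([-y_0,y_0])$. Since $\int|\delta f|\to0$, it converges there uniformly to $\bar v'+iW$. As $\bar p\ge0$, \eqref{in} holds there for some $M$ and large $s$. Lemma \ref{local} then extends the bound to $(1+\tau)y_0$. By induction, $z\to\bar v'+iW$ locally uniformly.

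Given a small $\eta>0$, choose $L$ with $|\bar v'|+|W|<\eta$ for $|y|\ge L$. After some time $s_2$ we have $v_y\le\eta$ and $|w|\le\eta$ at $|y|=L$, and $A>1+\eta$. These bounds persist on the trajectories that leave $[-L,L]$, because
\[
Dv_y\le(1-A+v_y/2)v_y,\qquad D|w|=(1-A+v_y)|w| .
\]
On the trajectories that are already outside at time $s_2$, $\omega$ is bounded by Lemma \ref{traj}, so $w=\omega/N\to0$ uniformly. Hence $\limsup\|w-W\|_{L^\infty}\le2\eta$. This proves both theorems. \qed

\section{Appendix}

\subsection*{Weighted identities}

For $w\in H^3$, the functions
\[
z=v'+iw,\qquad Q=\frac1y\int_0^yz=q+i\tilde q
\]
lie in the Hardy space of the upper half-plane. Here $q=v/y$ and $\Lambda q=\tilde q'$. For $U$ in that space $\int U^2=0$. If $U$ is H\"older continuous at $0$, then also $\int U/y=i\pi U(0)$ and $\int U^2/y=i\pi U(0)^2$.

\begin{lemma}\label{ident}
If $w(0)=0$ and $w'(0)=c$, then $\int b\,dr=\pi c/2$, $\int p\,dr=\pi c$, and
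\begin{align*}
\int\frac{pw}y&=\frac\pi2A^2,&\int\frac{pw}{y^2}&=0,&\int\frac{pw}{y^3}&=-\frac\pi2(k^2-c^2),\\
\int\frac{bw}y&=\frac\pi2A^2-[b]^2,&\int\frac{bw}{y^2}&=-\la b,\beta\ra,&\int\frac{bw}{y^3}&=-\frac\pi4(k^2-c^2)-[\beta]^2 .
\end{align*}
\end{lemma}

\begin{proof}
The first row follows by taking $U=z$ and $U=(z-A)/y$, since $\operatorname{Im}(z-A)^2=-2pw$.

Next take $U=(A-Q)/y=\beta+i\tilde\beta$, for which $U(0)=-(k+ic)/2$. This gives $\int b\,dr$, and then $\int p\,dr$, because $p/y^2=2\beta/y+\beta'$. For the second row, use this $U$ and $U=Q$ in
\[
\frac{bw}y=Af-\frac{q\tilde q}y-q\tilde q',\qquad\frac{bw}{y^2}=-\beta\tilde\beta+\beta\tilde q',\qquad\frac{bw}{y^3}=-\frac{2\beta\tilde\beta}y-\beta\tilde\beta' .\qedhere
\]
\end{proof}

\begin{lemma}[see \cite{BKP}]\label{force}
Equation \eqref{ric} holds with $\mathcal F=uH\omega_x-H(u\omega_x)\ge0$.
\end{lemma}

\begin{proof}
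Apply $-H$ to \eqref{eq} and use the analyticity of $z^2$. By translation it suffices to check the sign at $0$, without assuming $\omega(0)=0$. Take $w=\omega$. Since $w'=2\tilde q'+y\tilde q''$ and $\int y(Q')^2=0$,
\[
\pi\mathcal F(0)=\int qw'=[q]^2-\int yq'\tilde q'=[q]^2 .\qedhere
\]
\end{proof}

\subsection*{The asymmetric profiles}

\begin{lemma}\label{family}
For $f=g_{A,k}$,
\begin{equation}\label{drift}
\la b,\beta\ra=\pi Ak(1+k^2)\int_0^1\frac{t(1-t)}{k^2(1-t)^2+(1+t)^2}\,dt .
\end{equation}
For $A=1$, the quantity \eqref{G1} equals $-4k\la b,\beta\ra$. It is therefore negative when $k\neq0$.
\end{lemma}

\begin{proof}
By scaling take $A=1$. Integration by parts and Lemma \ref{ident} give
\begin{equation}\label{M}
\int bw'=-[b]^2,\qquad\int\beta w'=-2\la b,\beta\ra,\qquad\int\frac{\beta w'}y=-3[\beta]^2-\frac\pi4(k^2-1).
\end{equation}
With $\zeta=k+i$, we have $z=1/(1-\zeta y)$ and $\beta=\operatorname{Re}U$, where $U=-\int_0^1t\zeta(1-t\zeta y)^{-1}dt$. The residue at $y=1/\zeta$ gives
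\[
\int\beta w'=\frac12\operatorname{Im}\int\overline Uz'=\pi|\zeta|^2\operatorname{Re}\int_0^1\frac{t^2\bar\zeta\,dt}{(\zeta-t\bar\zeta)^2}=-2\pi|\zeta|^2\operatorname{Re}\int_0^1\frac{t\,dt}{\zeta-t\bar\zeta}.
\]
This is \eqref{drift}.

Let $L=-\log g_{1,k}$. Then $p=yL'/2$, so $\int L^2dr=4\int Lp\,dr$. Hence
\[
-\frac14\int L^2dr+2\int Lb\,dr=-\int L\beta'=\int L'\beta .
\]
Since $\Phi_0(f)=f-1+L$, \eqref{fb} gives
\[
\Gamma_1=\int L'\beta-\frac\pi4(1+k^2)-3[\beta]^2-(1+k^2)[b]^2 .
\]
Finally $L'=1/y-w'\big(1/y-2k+(1+k^2)y\big)$. Substituting \eqref{M} and $\int\beta/y=\pi/2$ leaves $\Gamma_1=-4k\la b,\beta\ra$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BKP} M. Bauer, B. Kolev, S. C. Preston, Geometric investigations of a vorticity model equation, \emph{J. Differential Equations} 260 (2016).
\bibitem{C} J. Chen, Singularity formation and global well-posedness for the generalized Constantin--Lax--Majda equation with dissipation, \emph{Nonlinearity} 33 (2020).
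\bibitem{CHH} J. Chen, T. Y. Hou, D. Huang, On the finite time blowup of the De Gregorio model for the 3D Euler equations, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{CLM} P. Constantin, P. D. Lax, A. Majda, A simple one-dimensional model for the three-dimensional vorticity equation, \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem{D} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979).
\bibitem{DG} S. De Gregorio, On a one-dimensional model for the three-dimensional vorticity equation, \emph{J. Stat. Phys.} 59 (1990).
\bibitem{EGM} T. M. Elgindi, T.-E. Ghoul, N. Masmoudi, Stable self-similar blowup for a family of nonlocal transport equations, \emph{Anal. PDE} 14 (2021); arXiv:1906.05811.
\bibitem{EJ} T. M. Elgindi, I.-J. Jeong, On the effects of advection and vortex stretching, \emph{Arch. Ration. Mech. Anal.} 235 (2020); arXiv:1701.04050.
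\bibitem{HQS} T. Y. Hou, X. Qin, P. Song, The periodic generalized Constantin--Lax--Majda equation II: global regularity and singularity formation, arXiv:2611.36523.
\bibitem{HL} D. Huang, X. Li, Asymptotically self-similar finite-time blowups of the generalized Constantin--Lax--Majda model and the 1D Hou--Luo model, arXiv:2611.37084.
\bibitem{HQWW} D. Huang, X. Qin, X. Wang, D. Wei, Self-similar finite-time blowups with smooth profiles of the generalized Constantin--Lax--Majda model, \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2305.05895.
\bibitem{KS} R. Killip, B. Simon, Sum rules for Jacobi matrices and their applications to spectral theory, \emph{Ann. of Math.} 158 (2003).
\bibitem{OSW} H. Okamoto, T. Sakajo, M. Wunsch, On a generalization of the Constantin--Lax--Majda equation, \emph{Nonlinearity} 21 (2008).
\bibitem{P} S. C. Preston, Solar models and McKean's breakdown theorem for the $\mu$CH and $\mu$DP equations, arXiv:2107.11917.
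\bibitem{Xu} J. Xu, The spectral picture of self-similar collapse in the Constantin--Lax--Majda equation, arXiv:2607.19762.
\end{thebibliography}
\end{document}
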